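\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dis}{dis}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}

\title[Pu's inequality near the round metric]{On the Gromov--Hausdorff local systolic optimality of real projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The systole of a Riemannian metric on $\RP^n$ is the length of its shortest non-contractible loop. Pu proved that the round metric has the largest systolic ratio when $n=2$. For $n\geq 3$ this is open, and local maximality was known only in the $C^2$-topology and finer ones. We construct a normal form for distance functions that are uniformly close to the round one. With it we prove, in every dimension $n\geq3$, that the round metric is a strict local maximizer in the Gromov--Hausdorff topology, and hence in the $C^0$-topology. No bound on the curvature or the injectivity radius is assumed. As an application, Pu's inequality holds for every metric whose conformal class is close on average to the round one, whatever its conformal factor.
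\end{abstract}

\maketitle

\section{Introduction}
\subsection{Antipodal manifolds}
Throughout, $n\geq3$ and $\Sph\subset\R^{n+1}$ is the unit sphere, with round metric $g_0$, distance $d$ and volume $V_0$. The induced metric on $\RP^n$ is also denoted by $g_0$. If $(M,g)$ is a closed Riemannian $n$-manifold that is not simply connected, its \emph{systole} $\sys(g)$ is the least length of a non-contractible loop, and its \emph{systolic ratio} is
\begin{align*}
\SR(M,g):=\frac{\sys(g)^n}{\Vol(M,g)}.
\end{align*}
For instance, $\SR(\RP^n,g_0)=2\pi^n/V_0$. The systole of a metric on $\RP^n$ is the least distance between two antipodal points of the double cover. This leads to the following definitions.

\begin{definition}\label{def_antipodal}
An \textbf{antipodal manifold} $(N,g,\sigma,\rho)$ consists of a closed, connected Riemannian $n$-manifold $(N,g)$, an isometric involution $\sigma$ without fixed points, and a $\sigma$-invariant pseudo-metric $\rho$ on $N$, such that:
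\begin{enumerate}
\item $\rho\leq d_g$, where $d_g$ is the Riemannian distance;
\item $\rho(x,\sigma x)\geq\pi$ for all $x\in N$;
\item every continuous map $\Phi:N\to\Sph$ that is \emph{odd}, meaning $\Phi\circ\sigma=-\Phi$, is surjective.
\end{enumerate}
\end{definition}

\begin{definition}
The \emph{distortion} of a map $\Phi:N\to\Sph$ is
\begin{align*}
\dis\Phi:=\sup_{x,y\in N}\big|\rho(x,y)-d(\Phi x,\Phi y)\big|.
\end{align*}
An antipodal manifold is \textbf{$\epsilon$-round} if it admits a map to $\Sph$, not necessarily continuous or odd, of distortion at most $\epsilon$.
\end{definition}

By the Borsuk--Ulam theorem, every metric on $\RP^n$ with systole $\pi$ gives an antipodal manifold with $\rho=d_g$. Examples of $\epsilon$-round ones are constructed in Sections \ref{sec_examples} and \ref{sec_conformal}.

\subsection{Local systolic inequalities for projective spaces}
Our main result is the theorem below, which is proved in Section \ref{sec_main}.

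\begin{theorem}\label{thm_main}
For every $n\geq3$ there is $\epsilon>0$ with the following property. If $g$ is a Riemannian metric on $M=\RP^n$ and the Gromov--Hausdorff distance from $(M,g)$ to $(\RP^n,g_0)$ is less than $\epsilon$, then
\begin{align}\label{eq_pu}
\SR(M,g)\leq\SR(\RP^n,g_0).
\end{align}
Equality holds if and only if $(M,g)$ is isometric to a rescaling of $(\RP^n,g_0)$. The same is true, with the same $\epsilon$, for every closed, connected $n$-manifold $M$ such that $\xi^n\neq0$ for all non-zero $\xi\in H^1(M;\mathbb Z_2)$.
\end{theorem}

In particular, \eqref{eq_pu} holds on a $C^0$-neighborhood of $g_0$. Theorem \ref{thm_main} follows from a statement about antipodal manifolds, which includes a stability estimate.

\begin{theorem}\label{thm_general}
For every $n\geq3$ there are $\epsilon,C>0$ such that every $\epsilon$-round antipodal manifold satisfies $\Vol(N,g)\geq V_0$. Equality holds if and only if there is an odd isometry $(N,g)\to\Sph$. Moreover,
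\begin{align}\label{eq_stability}
\inf_\Phi\int_N\sum_{i=1}^n(\lambda_i-1)^2\leq C\big(\Vol(N,g)-V_0\big),
\end{align}
where $\Phi$ ranges over the smooth odd maps $N\to\Sph$ and $\lambda_1,\dots,\lambda_n$ are the singular values of $d\Phi$.
\end{theorem}

Pu \cite{Pu} proved \eqref{eq_pu} for all metrics on $\RP^2$. In higher dimensions his argument covers the conformal class of $g_0$. Berger \cite{Berger} showed that $g_0$ is a critical point of the volume under deformations preserving the systole, and Gromov \cite{Gromov} proved \eqref{eq_pu} up to a dimensional constant. Whether \eqref{eq_pu} holds for all metrics on $\RP^n$ is one of the main open problems of systolic geometry, see \cite{APB}. We do not settle this global question. Theorem \ref{thm_main} settles its local form, for a topology that sees only the distance function. Our $\epsilon$ is not explicit.

Earlier local results come from the dynamics of the geodesic flow, and therefore involve derivatives of the metric. \'Alvarez Paiva and Balacheff \cite{APB} treated smooth deformations of $g_0$ that are not trivial to infinite order. Abbondandolo and Benedetti \cite{AB} proved that Zoll contact forms are $C^3$-local maximizers of the contact systolic ratio. Abbondandolo, Benedetti and Edtmair \cite{ABE} improved this to $C^2$, which gives \eqref{eq_pu} on a $C^2$-neighborhood of $g_0$. Sanjay \cite{Sanjay} extended the method of \cite{AB} to odd-symplectic forms. No statement about all contact forms can yield Theorem \ref{thm_main}, because Zoll contact forms are never $C^1$-local maximizers \cite{ABE}. For the related filling problem in dimension two, Z\"ust \cite{Zust} bounds the area of surfaces near the hemisphere from below, with an error term depending on the Hausdorff distance.

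In outline, our proof resembles those of \cite{AB} and \cite{Sanjay}. One first puts the perturbation in a normal form. The volume is then bounded below by the mean of an action function $S$, defined along the closed orbits of the unperturbed system, up to a remainder that the normal form makes negligible. Here both steps are carried out for distance functions, without using the geodesic flow of $g$.

Three ideas are borrowed. Building a map from averaged distance functions and bounding its Jacobian by a trace is the method of Besson, Courtois and Gallot \cite{BCG} and of Burago and Ivanov \cite{BI}. Controlling an almost non-negative X-ray transform by its mean, and then using injectivity, appears for smooth perturbations in \cite{CDS} and \cite{GL}. The final iteration is an excess decay argument in the manner of De Giorgi.

\subsection{Main technical results}
Fix an antipodal manifold, and put $V:=\Vol(N,g)$ and $\Delta:=V-V_0$. A \emph{chart} is a smooth odd map $\Phi:N\to\Sph$. It is surjective, but need not be injective. A \emph{section} of $\Phi$ is a Borel map $s:\Sph\to N$ with $\Phi\circ s=\mathrm{id}$ and $s(-a)=\sigma s(a)$. Sections exist: take a Borel right inverse over a Borel fundamental domain of the antipodal map and extend it. The \emph{deviation} of $(\Phi,s)$ is the function
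\begin{align*}
u(a,b):=\rho(s(a),s(b))-d(a,b),\qquad a,b\in\Sph.
\end{align*}
The mean action $\bar S\geq0$ and the excesses $0\leq E(\Phi)\leq\cE(\Phi)$ are defined in Section \ref{sec_prelim}. We write $\|\cdot\|_p$ for $L^p$-norms and $\|d\Phi\|$ for the essential supremum of the operator norm of $d\Phi$. The letters $c,C$ denote positive constants depending only on $n$. Constants with a subscript $\delta$ or $\eta$ may also depend on that parameter. No constant depends on $N$.

\subsubsection{Normal form theorem}
A change of coordinates on $\Sph$ makes the deviation small compared with the square root of the excess. The proof is in Section \ref{sec_normal}.

\begin{theorem}\label{thm_normal}
For every $\eta\in(0,1)$ there is $\kappa_\eta>0$ with the following property. Let $\Phi$ be a chart with section $s$ such that $\|d\Phi\|\leq2n$, $\dis\Phi\leq\kappa_\eta$ and $\cE(\Phi)\leq\kappa_\eta$. Then there is an odd diffeomorphism $G$ of $\Sph$, isotopic to the identity, such that the chart $\Phi_1:=G\circ\Phi$ and the deviation $u_1$ of $(\Phi_1,s\circ G^{-1})$ satisfy:
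\begin{enumerate}
\item $\|d\Phi_1\|\leq4n$ and $\dis\Phi_1\leq\eta$;
\item $\cE(\Phi_1)\leq C\cE(\Phi)$;
\item $\|u_1\|_2\leq C\eta\sqrt{\cE(\Phi)}$.
\end{enumerate}
\end{theorem}

\subsubsection{An estimate for the volume}
Fix a smooth function $\chi\geq0$ supported in $(\pi/4,3\pi/4)$, with $\int\chi=1$ and $\chi(\pi-r)=\chi(r)$. The next result is proved in Section \ref{sec_volume}.

\begin{theorem}\label{thm_volume}
For every $\delta\in(0,1/10)$ there is $\nu_\delta>0$ with the following property. Let $\Phi$ be a chart with $\dis\Phi\leq\nu_\delta$, let $s$ be a section, and let $u$ be the deviation. Then there is an odd Lipschitz map $\Phi':N\to\Sph$ with $\|d\Phi'\|\leq n+1$ such that:
\begin{enumerate}
\item $\Delta\geq cE(\Phi')-C_\delta V\dis\Phi$;
\item if $\|d\Phi\|\leq4n$, then
\begin{align*}
\Delta\geq c\int\chi(r)\bar S(r)\,dr+cE(\Phi')-\mathcal R,
\end{align*}
where
\begin{align*}
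\mathcal R=C\delta\,\cE(\Phi)+C_\delta\Big(\|u\|_2^2+\|u\|_2\sqrt{\cE(\Phi)}+\cE(\Phi)\dis\Phi\Big);
\end{align*}
\item $\dis\Phi'\leq C_\delta(\dis\Phi_0+\|u\|_2)$ for every chart $\Phi_0$.
\end{enumerate}
\end{theorem}

\subsection{Preliminaries}\label{sec_prelim}
\subsubsection{The action}
Two points $a\neq\pm b$ determine a great circle $\gamma_{ab}$, and $d(a,b)+d(b,-a)=\pi$. The \emph{action} measures by how much the corresponding broken path in $N$ is longer than $\pi$:
\begin{align*}
S(a,b):=u(a,b)+u(b,-a)=\rho(s(a),s(b))+\rho(s(b),\sigma s(a))-\pi.
\end{align*}
The triangle inequality and Definition \ref{def_antipodal}(2) give $S\geq0$. For $r\in(0,\pi)$, let $\bar u(r)$ and $\bar S(r)$ be the means of $u$ and $S$ over the pairs at distance $r$, taken with the rotation-invariant probability measure. Then
\begin{align}\label{eq_action}
\bar S(r)=\bar u(r)+\bar u(\pi-r)\geq0.
\end{align}

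\subsubsection{The excess}
Let $\Phi:N\to\Sph$ be odd and Lipschitz, and let $\lambda_i$ be the singular values of $d\Phi$. Put $e_\Phi:=\sum_i(\lambda_i-1)^2$ and $\Jac\Phi:=\prod_i\lambda_i$. By the area formula and surjectivity,
\begin{align*}
m(\Phi):=\int_N\Jac\Phi-V_0=\int_\Sph\big(\#\Phi^{-1}(a)-1\big)\,da\geq0.
\end{align*}
With $\Delta_+:=\max(\Delta,0)$, we define
\begin{align*}
E(\Phi):=\int_Ne_\Phi+m(\Phi),\qquad \cE(\Phi):=E(\Phi)+\Delta_+.
\end{align*}

\subsubsection{The X-ray transform}
Let $\Gamma$ be the manifold of oriented great circles, with its invariant probability measure. Let $\mathcal H$ be the Hilbert space of square-integrable symmetric $2$-tensors on $\Sph$ that are invariant under the antipodal map. For $h\in\mathcal H$, integration by arc length defines
\begin{align*}
Ih(\gamma):=\frac14\int_\gamma h(\dot\gamma,\dot\gamma),\qquad
Jh(a,b):=\frac12\int_{[a,b]}h(\dot\gamma,\dot\gamma),
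\end{align*}
where $[a,b]$ is the shortest arc from $a$ to $b$. The operator $I:\mathcal H\to L^1(\Gamma)$ is bounded, and
\begin{align}\label{eq_IJ}
Jh(a,b)+Jh(b,-a)=Ih(\gamma_{ab}).
\end{align}
We use the following theorem of Michel \cite{Michel}, see also \cite{Tsukamoto}.

\begin{theorem}[Michel]\label{thm_michel}
If $h\in\mathcal H$ is smooth and $Ih=0$, then $h=\mathcal L_Xg_0$, where $X$ is the lift of a smooth vector field on $\RP^n$.
\end{theorem}

\subsection{Applications}
Given a metric $g$ on $\RP^n$, let $f$ be the least positive function with $g\leq f^2g_0$. The \emph{mean dilatation} of $g$ is
\begin{align*}
K(g):=\frac1{\Vol(\RP^n,g)}\int_{\RP^n}f^n\,d\mathrm{vol}_{g_0}\geq1.
\end{align*}
It equals $1$ exactly when $g$ is conformal to $g_0$. Pu's averaging argument gives $\SR(\RP^n,g)\leq K(g)\SR(\RP^n,g_0)$. In Section \ref{sec_conformal} we show that the factor $K(g)$ can be removed when it is close to $1$.

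\begin{theorem}\label{thm_conformal}
For every $n\geq3$ there is $\epsilon>0$ such that \eqref{eq_pu} holds for every metric $g$ on $\RP^n$ with $K(g)\leq1+\epsilon$. Equality holds if and only if $g$ has constant curvature.
\end{theorem}

This applies to all metrics $e^{2\varphi}g_1$, where $g_1$ lies in a fixed $C^0$-neighborhood of $g_0$ and $\varphi$ is an arbitrary smooth function. Such metrics can be far from $g_0$ in the Gromov--Hausdorff distance.

\section{Proof of Theorems \ref{thm_main} and \ref{thm_general}}\label{sec_main}
We begin with Theorem \ref{thm_general}. Let $N$ be $\epsilon$-round, with $\epsilon$ small. Lemma \ref{lem_approx}(1) provides a chart $\Phi_0$ with $\dis\Phi_0\leq C\epsilon$.

\medskip\noindent\textbf{Step 1: Decay of the excess.}
Let $\eta\leq\nu_\delta$, and let $\Phi$ satisfy the hypotheses of Theorem \ref{thm_normal}. Apply Theorem \ref{thm_volume} to its normal form $\Phi_1$, and call the resulting map $\Phi'$. Since $\bar S\geq0$, the two theorems give
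\begin{align*}
cE(\Phi')\leq\Delta+(C\delta+C_\delta\eta)\,\cE(\Phi).
\end{align*}
Fix first $\delta$ and then $\eta$ so that $C\delta+C_\delta\eta\leq c/2$. Both now depend only on $n$. Using also Theorem \ref{thm_volume}(3), we find $C_1=C_1(n)$ such that
\begin{align}\label{eq_decay}
\cE(\Phi')\leq\tfrac12\cE(\Phi)+C_1\Delta_+,\qquad
\dis\Phi'\leq C_1\big(\epsilon+\sqrt{\cE(\Phi)}\big).
\end{align}

\medskip\noindent\textbf{Step 2: The inequality.}
Applying Theorem \ref{thm_volume}(1) and (3) to $\Phi_0$ itself gives a map $\Phi_0'$ with
\begin{align}\label{eq_start}
\cE(\Phi_0')\leq C(\Delta_++\epsilon V),\qquad\dis\Phi_0'\leq C\epsilon.
\end{align}
If $\Delta>\epsilon$, then $\cE(\Phi_0')\leq C\Delta$, and the theorem follows from Lemma \ref{lem_approx}(2). So assume $\Delta\leq\epsilon$.

Fix $\kappa\in(0,\kappa_\eta]$ with $C_1\sqrt\kappa\leq\kappa_\eta/2$. Let $\mathcal U$ be the set of charts with
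\begin{align*}
\|d\Phi\|\leq2n,\qquad\dis\Phi\leq\kappa_\eta,\qquad\cE(\Phi)\leq\kappa.
\end{align*}
Take $\epsilon$ small in terms of $\kappa$. By \eqref{eq_start} and \eqref{eq_decay}, the map $\Phi_0'$ and all the maps $\Phi'$ obtained from charts $\Phi\in\mathcal U$ have $\dis<\kappa_\eta$ and $\cE<\kappa$. By Lemma \ref{lem_approx}(2), each of them is a limit of charts in $\mathcal U$, with convergence of $\cE$. Hence $\mathcal U$ is non-empty, and $\mu:=\inf_{\mathcal U}\cE$ satisfies $\mu\leq\mu/2+C_1\Delta_+$. That is,
\begin{align}\label{eq_inf}
\mu\leq2C_1\Delta_+.
\end{align}

Suppose that $\Delta\leq0$. Then there are $\Phi_j\in\mathcal U$ with $\cE(\Phi_j)\to0$. Since $|\Jac\Phi_j-1|\leq C\sqrt{e_{\Phi_j}}$, we obtain
\begin{align*}
V=\lim_j\int_N\Jac\Phi_j=V_0+\lim_jm(\Phi_j)=V_0.
\end{align*}
Thus $\Delta\geq0$ in all cases, and \eqref{eq_inf} implies \eqref{eq_stability}.

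\medskip\noindent\textbf{Step 3: The case of equality.}
Let $\Delta=0$ and let $\Phi_j$ be as above. A subsequence converges uniformly to an odd Lipschitz map $\Phi$, which is surjective. For a smooth vector field $Y$ we have $|d\Phi_j(Y)|\leq(1+\sqrt{e_{\Phi_j}})|Y|$. Passing to the weak limit in $L^2$ shows that $\Phi$ is $1$-Lipschitz.

For the opposite inequality we use Lemmas \ref{lem_good} and \ref{lem_lift}, with $B_j,h_j,\beta_j$ the objects they associate with $\Phi_j$. Outside $B_j$, the map $\Phi_j$ is injective and has Jacobian at least $2^{-n}$. Integrating \eqref{eq_lift} gives
\begin{align*}
\iint_{(N\setminus B_j)^2}\big(d_g(x,y)-d(\Phi_jx,\Phi_jy)\big)_+\leq C\|Jh_j\|_1+C\int_\Gamma\beta_j\longrightarrow0.
\end{align*}
Since $\Vol(B_j)\to0$, continuity yields $d_g(x,y)\leq d(\Phi x,\Phi y)$ for all $x,y$. So $\Phi$ is an isometry, and Theorem \ref{thm_general} is proved.

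\medskip\noindent\textbf{Step 4: Proof of Theorem \ref{thm_main}.}
Let $N\to M$ and $L\geq\sys(g)$ be given by Proposition \ref{prop_GH}. Theorem \ref{thm_general} gives $2(\pi/L)^n\Vol(M,g)\geq V_0$, which implies \eqref{eq_pu}. If equality holds, the odd isometry descends to an isometry from $(M,(\pi/L)^2g)$ to $(\RP^n,g_0)$. The converse is clear.\qed

\section{Examples of almost round antipodal manifolds}\label{sec_examples}

\begin{proposition}\label{prop_GH}
Let $(M,g)$ be as in Theorem \ref{thm_main}, with $\epsilon$ small. There is a connected double cover $N\to M$, with deck transformation $\sigma$, such that the following holds for $L:=\min_xd_g(x,\sigma x)$. With the metric $(\pi/L)^2g$ and its distance function, $N$ is a $C\epsilon$-round antipodal manifold.
\end{proposition}

\begin{proof}
There is a map $M\to\RP^n$ that changes distances by at most $2\epsilon$ and has $2\epsilon$-dense image. Embed $\RP^n$ in a Euclidean space, average this map with a fine partition of unity, and project back to $\RP^n$. We get a continuous map $F$ with the same two properties, with $\epsilon':=C\epsilon$ in place of $2\epsilon$. Define
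\begin{align*}
N:=\{(p,a)\in M\times\Sph:F(p)=[a]\},\quad\sigma(p,a):=(p,-a),\quad\phi(p,a):=a,
\end{align*}
and lift $g$ to $N$. We make two observations.

First, if $d_g(x,y)\leq1$, then $d(\phi x,\phi y)\leq d_g(x,y)+\epsilon'$. Indeed, as $z$ runs along a shortest path from $x$ to $y$, the distance from $[\phi x]$ to $[\phi z]$ in $\RP^n$ is at most $1+\epsilon'<\pi/2$. By continuity it equals $d(\phi x,\phi z)$.

Second, if $d(\phi x,\phi y)\leq0.9$, then $d_g(x,y)\leq d(\phi x,\phi y)+\epsilon'$. Indeed, one of the points $y,\sigma y$ lies within this distance of $x$, and the first observation excludes $\sigma y$.

Cut the arc from $\phi x$ to $\phi y$ into four equal pieces. As $\phi(N)$ is $\epsilon'$-dense, the second observation gives $d_g(x,y)\leq d(\phi x,\phi y)+C\epsilon$ for all $x,y$. So $N$ is connected and has diameter at most $4$. Cutting a shortest path in $N$ into four equal pieces then gives $d(\phi x,\phi y)\leq d_g(x,y)+C\epsilon$. In particular $|L-\pi|\leq C\epsilon$, and $\phi$ has distortion at most $C\epsilon$ after rescaling.

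It remains to check Definition \ref{def_antipodal}(3). The class $\xi\in H^1(M;\mathbb Z_2)$ of the cover is non-zero, so $\xi^n\neq0$. An odd map $N\to\Sph$ that misses a point also misses its antipode, and so yields an odd map to the equator. Then $\xi$ is pulled back from $\RP^{n-1}$, which is impossible.
\end{proof}

\section{Proof of the normal form theorem}\label{sec_normal}
In the three lemmas below, $\Phi$ is a chart with $\|d\Phi\|\leq4n$ and $\dis\Phi\leq1$, $s$ is a section, and $\cE:=\cE(\Phi)$. Let $A\subset\Sph$ be the set of points that have exactly one preimage $x$, with $e_\Phi(x)<1/4$. At such an $x$ all $\lambda_i$ lie in $(1/2,3/2)$. So $A$ is open and symmetric, and $s|_A$ is smooth. Put
\begin{align*}
B:=N\setminus\Phi^{-1}(A),\qquad
h:=\begin{cases}s^*g-g_0&\text{on }A,\\0&\text{on }\Sph\setminus A.\end{cases}
\end{align*}
On $A$ the eigenvalues of $h$ are $\lambda_i^{-2}-1\in(-5/9,3)$. In particular $h\in\mathcal H$.

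\begin{lemma}\label{lem_good}
We have $\Vol(B)+\Vol(\Sph\setminus A)+\|h\|_2^2\leq C\cE$ and $\int_\Sph\tr h\leq C\cE$.
\end{lemma}

\begin{proof}
The set $\{e_\Phi\geq1/4\}$ has volume at most $4\cE$. On the rest of $B$ we have $\Jac\Phi\geq2^{-n}$, and every value has at least two preimages. By the area formula this rest has volume at most $2^{n+1}m(\Phi)$. Since $\Sph\setminus A=\Phi(B)$ and $|h|^2\leq Ce_\Phi\circ s$ on $A$, the first bound follows. The second follows from the first and from
\begin{align*}
V\geq\int_A\sqrt{\det(1+h)}\geq\Vol(A)+\frac12\int_\Sph\tr h-C\|h\|_2^2.
\end{align*}
\end{proof}

Preimages of great circles will serve as perturbed closed orbits. For an arc $\alpha$ of a great circle, let $\beta(\alpha)$ be the one-dimensional Hausdorff measure of $B\cap\Phi^{-1}(\alpha)$.

\begin{lemma}\label{lem_lift}
We have $\int_\Gamma\beta(\gamma)\,d\gamma\leq C\cE$. For almost every $\gamma\in\Gamma$ and every arc $\alpha\subset\gamma$ with distinct endpoints $a,b\in A$,
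\begin{align}\label{eq_lift}
d_g(s(a),s(b))\leq\operatorname{length}(\alpha)+\frac12\int_\alpha h(\dot\gamma,\dot\gamma)+\beta(\alpha).
\end{align}
\end{lemma}

\begin{proof}
Let $Z\to N$ be the pullback under $\Phi$ of the unit tangent bundle of $\Sph$. The pulled-back connection makes it a Riemannian submersion whose fibers are unit spheres. Let $P:Z\to\Gamma$ send a unit vector to the great circle tangent to it. Then $\|dP\|\leq C$ and $\dim Z=\dim\Gamma+1$.

By Sard's theorem, $P^{-1}(\gamma)$ is a closed $1$-manifold for almost every $\gamma$. The map $P$ is an injective immersion on each fiber of $Z$. Hence the projection to $N$ embeds $P^{-1}(\gamma)$ with image $\Phi^{-1}(\gamma)$, and it does not increase length. The coarea formula for $P$ gives
\begin{align*}
\int_\Gamma\beta(\gamma)\,d\gamma\leq C\Vol(Z|_B)\leq C\Vol(B)\leq C\cE.
\end{align*}

Fix such a $\gamma$, and let $\tilde\gamma$ be the circle of $\Phi^{-1}(\gamma)$ through $s(a)$. Since $a$ is a regular value with a single preimage, $\Phi:\tilde\gamma\to\gamma$ has degree $\pm1$. It is therefore surjective, and $s(b)\in\tilde\gamma$. The two components of $\tilde\gamma\setminus\{s(a),s(b)\}$ are mapped into $\gamma\setminus\{a,b\}$, and by surjectivity into different components. So $s(a)$ and $s(b)$ are joined by an embedded arc in $\Phi^{-1}(\alpha)$. Its length is at most
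\begin{align*}
\int_{\alpha\cap A}\sqrt{1+h(\dot\gamma,\dot\gamma)}+\beta(\alpha),
\end{align*}
and \eqref{eq_lift} follows from $\sqrt{1+t}\leq1+t/2$.
\end{proof}

The systolic condition turns this upper bound into a two-sided one. The errors have order $\cE$, which is quadratic on the scale of $\|h\|_2$.

\begin{lemma}\label{lem_three}
The following hold:
\begin{enumerate}
\item $\|Ih\|_1\leq C\cE$;
\item $\|u-Jh\|_1\leq C\cE$;
\item $\bar u(r)\leq C(r+\dis\Phi)\,\cE$ for all $r\in(0,\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\gamma$ misses $A$, then $Ih(\gamma)=0$. Otherwise apply \eqref{eq_lift} to a half circle with endpoints $\pm a\in A$. Since $d_g(s(a),\sigma s(a))\geq\pi$, we get $Ih\geq-\beta$ almost everywhere on $\Gamma$. Hence $|Ih|\leq Ih+2\beta$. The integral of $Ih$ is a fixed positive multiple of $\int\tr h$, so Lemmas \ref{lem_good} and \ref{lem_lift} apply.

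(2) For almost every $(a,b)\in A\times A$, inequality \eqref{eq_lift} gives $u(a,b)\leq Jh(a,b)+\beta(\gamma_{ab})$, and likewise for the pair $(b,-a)$. Using $S\geq0$ and \eqref{eq_IJ}, we find
\begin{align*}
u(a,b)\geq-u(b,-a)\geq Jh(a,b)-Ih(\gamma_{ab})-\beta(\gamma_{ab}).
\end{align*}
Thus $|u-Jh|\leq|Ih|+\beta$ on $A\times A$. The map $(a,b)\mapsto\gamma_{ab}$ sends the product measure to a multiple of the invariant measure, so the integral over $A\times A$ is at most $C\cE$. The remaining pairs have measure at most $C\cE$, and $|u-Jh|\leq C$ there.

(3) For almost every pair at distance $r$,
\begin{align*}
u(a,b)\leq Jh(a,b)+\beta([a,b])+(\dis\Phi+Cr)\,\mathbf 1_{\{(a,b)\notin A\times A\}}.
\end{align*}
The means of the first two terms on the right are $\frac r{2nV_0}\int\tr h$ and $\frac r{2\pi}\int_\Gamma\beta$. The mean of the indicator function is at most $C\cE$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_normal}]
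Let $k=\mathcal L_Xg_0$ be the orthogonal projection of $h$ to the finite-dimensional space $\mathcal K_\eta$ of Lemma \ref{lem_linear}. Then $\|k\|_2\leq\|h\|_2\leq C\sqrt\cE$, and by Lemma \ref{lem_three}(1),
\begin{align}\label{eq_hk}
\|J(h-k)\|_2\leq C\eta\sqrt\cE+C_\eta\cE.
\end{align}
Let $G_t$ be the flow of $X$, which consists of odd maps, and put $G:=G_1$. Since $\|X\|_{C^2}\leq C_\eta\sqrt\cE$, taking $\kappa_\eta$ small makes $G_t$ as $C^1$-close to the identity as we wish, for all $t\in[0,1]$. In particular we may assume that $\|d\Phi_1\|\leq4n$ and $\dis\Phi_1\leq\eta^2$. This proves (1).

We may also assume that $\Jac G\leq2$, so that $m(\Phi_1)\leq2m(\Phi)$. The tensor $k':=G^*g_0-g_0=\int_0^1G_t^*k\,dt$ is bounded by $1$ and satisfies $\|k'\|_2\leq2\|k\|_2$. The singular values of $d\Phi_1$ differ from those of $d\Phi$ by at most $C|k'|\circ\Phi$. Integrating separately over $N\setminus B$ and $B$ gives
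\begin{align*}
\int_Ne_{\Phi_1}\leq2\int_Ne_\Phi+C\|k'\|_2^2+C\Vol(B)\leq C\cE.
\end{align*}
This proves (2), with a constant independent of $\eta$.

For $b\neq\pm a$ we have $G_tb\neq\pm G_ta$, and the first variation formula gives
\begin{align*}
q(a,b):=d(Ga,Gb)-d(a,b)=\int_0^1Jk(G_ta,G_tb)\,dt.
\end{align*}
As $G_t$ tends to the identity in $C^1$, composition with $G_t\times G_t$ tends strongly to the identity on $L^2(\Sph\times\Sph)$. The convergence is in norm on the finite-dimensional space $J(\mathcal K_\eta)$. So $\|q-Jk\|_2\leq\eta\|k\|_2$ if $\kappa_\eta$ is small.

The function $\tilde u:=u_1\circ(G\times G)=u-q$ is the sum of
\begin{align*}
f_1:=u-Jh\qquad\text{and}\qquad f_2:=J(h-k)+(Jk-q).
\end{align*}
By Lemma \ref{lem_three}(2), $\|f_1\|_1\leq C\cE$. By \eqref{eq_hk}, $\|f_2\|_2\leq C\eta\sqrt\cE$ once $C_\eta\sqrt{\kappa_\eta}\leq\eta$. Since $|\tilde u|\leq\dis\Phi_1\leq\eta^2$,
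\begin{align*}
\|\tilde u\|_2^2=\int\tilde uf_1+\int\tilde uf_2\leq C\eta^2\cE+C\eta\sqrt\cE\,\|\tilde u\|_2.
\end{align*}
Hence $\|u_1\|_2\leq2\|\tilde u\|_2\leq C\eta\sqrt\cE$, which is (3).
\end{proof}

\section{Proof of Theorem \ref{thm_volume}}\label{sec_volume}
\noindent\textbf{Step 1: The map $\Phi'$.}
Choose a smooth function $w:[0,\infty)\to[0,1]$ that vanishes on $[0,\delta]$, increases to $1$ on $[\delta,2\delta]$, and satisfies $w'=-\chi$ on $[2\delta,\infty)$. It is supported in $[\delta,3\pi/4]$, and $\frac12\leq\int w\leq3$. Define
\begin{align*}
\psi(r):=\int_r^\infty\frac{w(t)}{\sin^nt}\,dt,\qquad
\Psi(x):=\int_\Sph\psi\big(\rho(x,s(b))\big)\,b\,db\in\R^{n+1}.
\end{align*}
The map $\Psi$ is Lipschitz. It is odd because $\rho(\sigma x,s(b))=\rho(x,s(-b))$.

Fix $x\in N$, and write $a:=\Phi(x)$, $r:=d(a,b)$,
\begin{align*}
u_x(b):=\rho(x,s(b))-r,\qquad v(x):=\|u_x\|_2\leq C\dis\Phi.
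\end{align*}
Let $W:=\Vol(S^{n-1})\int w$. Polar coordinates at $a$ and an integration by parts give
\begin{align}\label{eq_round}
\int_\Sph\psi(r)\,b\,db=\frac Wna,\qquad-\int_\Sph\psi'(r)\sin r\,db=W.
\end{align}
By Taylor's formula, $\Psi(x)=\frac Wna+O_\delta(v)$ and
\begin{align}\label{eq_normalpart}
\langle\Psi(x),a\rangle=\frac Wn+\int_\Sph\psi'(r)\cos r\,u_x(b)\,db+O_\delta(v^2).
\end{align}
For small $\nu_\delta\leq1$, the map $\Phi':=\Psi/|\Psi|$ is therefore well defined, odd and Lipschitz. The point $a':=\Phi'(x)$ satisfies $d(a,a')\leq C_\delta v\leq\delta/2$.

\medskip\noindent\textbf{Step 2: The sum of the singular values.}
The functions $\rho(\cdot,s(b))$ are $1$-Lipschitz. By the theorems of Rademacher and Fubini, we may differentiate under the integral at almost every $x$:
\begin{align*}
d_x\Phi'=\frac1{|\Psi(x)|}\int_\Sph\psi'(r+u_x)\,\big(b-\langle b,a'\rangle a'\big)\otimes d_x\rho(\cdot,s(b))\,db.
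\end{align*}
The sum of the singular values is a norm on linear maps, and $\psi'\leq0$. So the singular values $\lambda_i'$ of $d_x\Phi'$ satisfy
\begin{align*}
\sum_i\lambda_i'\leq\frac{T}{\langle\Psi(x),a\rangle},\qquad
T:=-\int_\Sph\psi'(r+u_x)\sin d(a',b)\,db.
\end{align*}
The function $z\mapsto-\int\psi'(r)\sin d(z,b)\,db$ is smooth for $d(a,z)<\delta$ and invariant under the rotations fixing $a$. By \eqref{eq_round}, its value at $a'$ is $W+O_\delta(v^2)$. Since $|\sin d(a',b)-\sin r|\leq C_\delta v$, we obtain
\begin{align*}
T=W-\int_\Sph\psi''(r)\sin r\,u_x(b)\,db+O_\delta(v^2).
\end{align*}
Differentiating $w=-\psi'\sin^n$ gives $-\psi''\sin-n\psi'\cos=w'/\sin^{n-1}$. Together with \eqref{eq_normalpart}, this yields
\begin{align}\label{eq_trace}
\sum_i\lambda_i'\leq n+\ell(x)+C_\delta v(x)^2,\qquad
\ell(x):=\frac nW\int_\Sph\frac{w'(r)}{\sin^{n-1}r}\,u_x(b)\,db.
\end{align}
Here $|\ell|\leq C_\delta v$. For small $\nu_\delta$, the number $t:=\ell+C_\delta v^2$ lies in $[-1,1]$. In particular $\|d\Phi'\|\leq n+1$.

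\medskip\noindent\textbf{Step 3: The Jacobian.}
On $[0,n+1]$ we have $\lambda\leq\exp\big(\lambda-1-c(\lambda-1)^2\big)$. Since $e_{\Phi'}\leq C$ and $|t|\leq1$, it follows from \eqref{eq_trace} that
\begin{align*}
\Jac\Phi'\leq\exp(t-ce_{\Phi'})\leq1+t+t^2-c'e_{\Phi'},
\end{align*}
where $c'\in(0,1]$ depends only on $n$. Integration over $N$ gives
\begin{align}\label{eq_integrated}
\Delta\geq c'E(\Phi')-\int_N\ell-C_\delta\int_Nv^2.
\end{align}
As $|\ell|+v^2\leq C_\delta\dis\Phi$, assertion (1) follows.

\medskip\noindent\textbf{Step 4: The linear term.}
Suppose that $\|d\Phi\|\leq4n$, and use the notation of Section \ref{sec_normal}. On $A$, the pullback under $s$ of the volume of $N$ has density $1+O(|h|)$. Also $\int_\Sph v(s(a))^2da=\|u\|_2^2$. By Lemma \ref{lem_good} and the Cauchy--Schwarz inequality,
\begin{align*}
\int_Nv^2&\leq C\big(\|u\|_2^2+\cE\dis\Phi\big),\\
\int_N\ell&\leq\int_\Sph\ell(s(a))\,da+C_\delta\big(\|u\|_2\sqrt\cE+\cE\dis\Phi\big).
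\end{align*}
In polar coordinates,
\begin{align*}
\int_\Sph\ell(s(a))\,da=\frac{nV_0}{\int w}\int_0^\pi w'(r)\bar u(r)\,dr.
\end{align*}
The factor in front is bounded above and below independently of $\delta$. On $[\delta,2\delta]$ the function $w'$ is a probability density. Using Lemma \ref{lem_three}(3) there, and \eqref{eq_action} with the symmetry of $\chi$ elsewhere, we get
\begin{align*}
\int_0^\pi w'\bar u\leq C(\delta+\dis\Phi)\,\cE-\frac12\int\chi\bar S.
\end{align*}
Inserting these bounds in \eqref{eq_integrated} proves (2).

\medskip\noindent\textbf{Step 5: The distortion.}
Put $y:=\Phi_0\circ s$ and $\tau:=\dis\Phi_0+\|u\|_2$. The function $\langle y(a),y(b)\rangle-\langle a,b\rangle$ is bounded in absolute value by $\dis\Phi_0+|u(a,b)|$. Multiplying it by $a$ and integrating in $a$ gives
\begin{align*}
\|Qy-\mathrm{id}\|_2\leq C\tau,\qquad\text{where } Q:=\frac{n+1}{V_0}\int_\Sph a\,y(a)^{\mathsf T}da.
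\end{align*}
Multiplying $Qy(b)-b$ by $b^{\mathsf T}$ and integrating gives $|QQ^{\mathsf T}-1|\leq C\tau$. By polar decomposition there is $R\in O(n+1)$ with $\|Ry-\mathrm{id}\|_2\leq C\tau$. For every $x\in N$,
\begin{align*}
\big|\rho(x,s(b))-d(R\Phi_0(x),b)\big|\leq\dis\Phi_0+d(Ry(b),b).
\end{align*}
By \eqref{eq_round}, $|\Psi(x)-\frac WnR\Phi_0(x)|\leq C_\delta\tau$. So $\Phi'$ is uniformly within $C_\delta\tau$ of $R\Phi_0$, and (3) follows.\qed

\section{Almost conformal metrics}\label{sec_conformal}
\subsection{Proof of Theorem \ref{thm_conformal}}
Suppose that the theorem fails. Then there are metrics $g_j$ of non-constant curvature with $K(g_j)\to1$, $\sys(g_j)=\pi$ and volume at most $V_0/2$. Lift them to $\Sph$. Let $d_j$ be their distances and $f_j$ the functions in the definition of $K(g_j)$.

Every great circle has $g_j$-length at least $2\pi$, so the mean of $f_j$ is at least $1$. The mean of $f_j^n$ is at most $K(g_j)$. The inequality $t^n\geq1+n(t-1)+c|t-1|^n$ for $t\geq0$ gives
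\begin{align*}
\theta_j:=\|f_j-1\|_n\longrightarrow0.
\end{align*}

The distances $d_j$ need not converge uniformly, since $g_j$ may have long thin spikes. We collapse these by a suitable choice of $\rho$. For $z\in\Sph$, let $F_z(x)$ be the truncation of $\frac12\big(d_j(x,-z)-d_j(x,z)\big)$ to the interval $[-\pi/2,\pi/2]$. This function is odd and $1$-Lipschitz for $d_j$, and $F_z(z)=\pi/2$. Hence
\begin{align*}
\rho_j(x,y):=\sup_z|F_z(x)-F_z(y)|
\end{align*}
makes $(\Sph,g_j)$ an antipodal manifold. We claim that $\rho_j\to d$ uniformly. For large $j$, Theorem \ref{thm_general} then shows that $g_j$ is round, which is a contradiction.

\medskip\noindent\textbf{Step 1: Small balls have small $\rho_j$-diameter.}
We argue as in Gehring's oscillation lemma \cite{Gehring}. Let $D_t$ be the closed round ball of radius $t$ about a given point, and let $r\in(0,\pi/8)$. Choose $t\in[r,2r]$ with $r\int_{\partial D_t}f_j^n\leq\int_{D_{2r}}f_j^n$, and fix $p\in\partial D_t$. The gradient of $d_j(p,\cdot)$ along $\partial D_t$ is bounded by $f_j$. Since $n>\dim\partial D_t$, Morrey's inequality bounds the diameter $\tau$ of $\partial D_t$ for $d_j$:
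\begin{align*}
\tau\leq Ct^{1/n}\|f_j\|_{L^n(\partial D_t)}\leq C\|f_j\|_{L^n(D_{2r})}\leq C(r+\theta_j).
\end{align*}

Let $x\in D_t$. If $y\notin D_t$, every path from $x$ to $y$ meets $\partial D_t$, and so
\begin{align*}
0\leq d_j(x,p)+d_j(p,y)-d_j(x,y)\leq2\tau.
\end{align*}
Thus $|F_z(x)-F_z(p)|\leq\tau$ if neither $z$ nor $-z$ lies in $D_t$. If $z\in D_t$, every path from $x$ to $-z$ meets $\partial D_t$ and later $-\partial D_t$. Therefore
\begin{align*}
d_j(x,-z)\geq d_j(x,p)+d_j(p,-p)+d_j(p,z)-4\tau\geq d_j(x,z)+\pi-4\tau,
\end{align*}
and $\pi/2-2\tau\leq F_z(x)\leq\pi/2$. The case $-z\in D_t$ follows from $F_{-z}=-F_z$. So $D_r$ has $\rho_j$-diameter at most $2\tau\leq C(r+\theta_j)$.

\medskip\noindent\textbf{Step 2: Convergence.}
Let $\alpha$ be a shortest round arc from $a$ to $b$. Consider the rotations $R$ that move every point by at most $r$. The mean $g_j$-length of $R\alpha$ over these rotations is at most $d(a,b)+C_r\theta_j$, where $C_r$ depends only on $n$ and $r$. Choose $R$ for which the length is at most this mean, and apply Step 1 at $a$ and at $b$. This gives
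\begin{align*}
\rho_j(a,b)\leq d(a,b)+Cr+C_r\theta_j.
\end{align*}
As $r$ is arbitrary, $\rho_j\leq d+o(1)$ uniformly. Finally,
\begin{align*}
\rho_j(a,b)\geq\pi-\rho_j(b,-a)\geq d(a,b)-o(1),
\end{align*}
which proves the claim.\qed

\section{Appendix: Some facts about odd maps and tensors}
\subsection{Approximation by charts}
\begin{lemma}\label{lem_approx}
Let $N$ be an antipodal manifold.
\begin{enumerate}
\item If $N$ is $\epsilon$-round and $0<\epsilon\leq1/10$, there is a chart with distortion at most $C\epsilon$.
\item If $\Phi:N\to\Sph$ is odd and Lipschitz with $\|d\Phi\|\leq n+1$, there are charts $\Phi_j$ with $\|d\Phi_j\|\leq2n$, $\dis\Phi_j\to\dis\Phi$ and $E(\Phi_j)\to E(\Phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\dis\phi\leq\epsilon$. Take a smooth partition of unity $(\zeta_i)$ whose supports have $d_g$-diameter at most $\epsilon$, and points $x_i$ in these supports. The map $F:=\sum_i\zeta_i\phi(x_i)$ satisfies $|F-\phi|\leq2\epsilon$. Definition \ref{def_antipodal}(2) gives $|\phi\circ\sigma+\phi|\leq\epsilon$. So the smooth odd map $\frac12(F-F\circ\sigma)$ is within $3\epsilon$ of $\phi$, and we normalize it.

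(2) Mollify $\Phi$ in local coordinates and patch with a partition of unity. This gives smooth maps $F_j:N\to\R^{n+1}$ with $F_j\to\Phi$ uniformly, $dF_j\to d\Phi$ almost everywhere, and $\limsup\|dF_j\|\leq n+1$. The normalizations of $\frac12(F_j-F_j\circ\sigma)$ have the same three properties. Dominated convergence concludes the proof.
\end{proof}

\subsection{The linearized normal form}
\begin{lemma}\label{lem_linear}
The operator $J:\mathcal H\to L^2(\Sph\times\Sph)$ is compact. For every $\eta>0$ there is a finite-dimensional subspace $\mathcal K_\eta\subset\mathcal H$ such that:
\begin{enumerate}
\item each $k\in\mathcal K_\eta$ equals $\mathcal L_Xg_0$ for the lift $X$ of a smooth vector field on $\RP^n$ with $\|X\|_{C^2}\leq C_\eta\|k\|_2$;
\item if $k$ is the orthogonal projection of $h\in\mathcal H$ to $\mathcal K_\eta$, then
\begin{align*}
\|J(h-k)\|_2\leq\eta\|h\|_2+C_\eta\|Ih\|_1.
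\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi^t$ be the geodesic flow on the unit tangent bundle of $\Sph$, and put $\hat h(\theta):=\frac12h(\theta,\theta)$. Invariance of the Liouville measure gives
\begin{align*}
\|Jh\|_2^2=\int_0^\pi\Big\|\int_0^r\hat h\circ\varphi^t\,dt\Big\|_2^2\sin^{n-1}r\,dr=\int_0^\pi\omega(t)\,\langle\hat h\circ\varphi^t,\hat h\rangle\,dt,
\end{align*}
where $\omega(t)=2\int_t^\pi(r-t)\sin^{n-1}r\,dr$. Since $\omega(t)/\sin^{n-1}t\leq Ct^{1-n}$, polar coordinates show that $J^*J$ is an integral operator whose kernel is bounded by $Cd(a,b)^{1-n}$. Such weakly singular operators are compact. Hence $J$ is compact.

The space $\mathcal K:=\ker I$ is closed and invariant under $SO(n+1)$. Averaging against a smooth approximate identity on this group shows that smooth tensors are dense in $\mathcal K$. As $J$ is compact, there is a finite-dimensional space $\mathcal K_\eta\subset\mathcal K$ of smooth tensors such that $J$ has norm at most $\eta/2$ on the orthogonal complement of $\mathcal K_\eta$ in $\mathcal K$. Assertion (1) follows by applying Theorem \ref{thm_michel} to a basis of $\mathcal K_\eta$.

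For $h\in\mathcal K^\perp$ we claim that $\|Jh\|_2\leq\frac\eta2\|h\|_2+C_\eta\|Ih\|_1$. Otherwise there are unit vectors $h_j\in\mathcal K^\perp$ with $\|Jh_j\|_2>\frac\eta2+j\|Ih_j\|_1$. Then $Ih_j\to0$, so every weak limit of $(h_j)$ lies in $\mathcal K\cap\mathcal K^\perp=\{0\}$. Compactness gives $Jh_j\to0$, a contradiction. Assertion (2) follows by splitting $h-k$ into its components in $\mathcal K$ and $\mathcal K^\perp$.
\end{proof}

\end{document}
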